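\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Az}{\mathbb A}
\newcommand{\Fz}{\mathbb F}
\newcommand{\Nz}{\mathbb N}
\newcommand{\Qz}{\mathbb Q}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\fo}{\mathfrak o}
\newcommand{\Et}{E_{\mathrm{tail}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\mathrm{dist}}

\title[The orbit structure of minimal Cantor systems]{The orbit structure of the $ax+b$-semigroup and of other minimal Cantor systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
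\subjclass[2020]{Primary: 37B05, 46L55; Secondary: 03E15}
\keywords{orbit equivalence, purely infinite, AF relation, $ax+b$-semigroup}

\begin{document}

\begin{abstract}\noindent
We classify, up to topological orbit equivalence, the minimal and essentially free dynamical systems on the Cantor set which have comparison and are continuously hyperfinite. The set of invariant probability measures is a complete invariant, also when it is empty. Thus the system behind Cuntz's algebra $\cQ_\Nz$, its analogues for all number fields and the system behind $\cO_2$ have the same orbit structure. It also follows that every free minimal action of a polycyclic group, of a locally nilpotent group or of an amenable linear group over $\overline{\Qz}$ is orbit equivalent to a single homeomorphism.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The $C^*$-algebra $\cQ_\Nz$ of \cite{Cu} comes from a dynamical system, the action of the $ax+b$-semigroup over $\Nz$ on the Cantor set $\hat\Zz$. Cuntz found that the algebra forgets much of this system: up to stabilization it also arises from an action on the real line. For the analogous systems over number fields the $C^*$-algebras are all isomorphic \cite{LL}, whereas the groupoid determines the field \cite{BL}. Here we determine a third basic invariant, the partition of the space into orbits, as a case of a general classification theorem.

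Two systems are orbit equivalent if a homeomorphism carries the orbits of one onto the orbits of the other. Giordano, Putnam and Skau \cite{GPS1} showed that minimal homeomorphisms of the Cantor set are classified in this sense by their invariant measures. With Matui they extended this to actions of $\Zz^d$ \cite{GMPS}, and it is a well-known conjecture that the same holds for all countable amenable groups. For purely infinite systems such as that of $\cQ_\Nz$, which have no invariant measure, we know of no earlier classification.

We treat both kinds of system together. Call a system continuously hyperfinite if its points can be coded continuously by sequences, in such a way that two points lie in one orbit exactly when their codes differ in finitely many places. Theorem \ref{main} says that a minimal, essentially free system with comparison has this property if and only if it is orbit equivalent either to a minimal homeomorphism or to the system of $\cO_2$. Such systems are therefore classified by their invariant measures. This is a topological counterpart of the classification of hyperfinite Borel relations in \cite{DJK}.

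On the purely infinite side there is thus only one relation. For instance, there is a homeomorphism $h:\hat\Zz\to\{0,1\}^\Nz$ such that $y=ax+b$ for some rational $a>0$ and $b$ if and only if $h(x)$ and $h(y)$ have a common tail. The same relation is obtained from every number field and from every simple Cuntz--Krieger algebra.

On the finite side we obtain the conjecture for free actions of all polycyclic groups, all countable locally nilpotent groups, all amenable subgroups of $GL_n(\overline\Qz)$ and the lamplighter group. We do not settle it for all amenable groups. For a free action with comparison we show that it is equivalent to continuous hyperfiniteness.

The main tool is an absorption theorem for AF relations. It follows the scheme of Matui \cite{Ma}, whose theorem requires the absorbed set to be \'etale and the absorbed relation to be AF. A new splitting lemma removes both requirements. Continuous codings of the kind introduced for abelian and nilpotent groups in \cite{GJ} and \cite{SS} can then replace the Euclidean geometry of \cite{GMPS}. We construct such codings from the dimension estimates of \cite{CJMST}. In the purely infinite case we need in addition a general position theorem for a model system. The last section treats systems with invariant measures and completes the classification.

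\section{The orbit relation of the $ax+b$-semigroup over $\Nz$}
We include $0$ in $\Nz$. The generators of $\cQ_\Nz$ act on $\hat\Zz$ by $x\mapsto x+1$ and $x\mapsto nx$. Two points $x,y$ are connected by these maps and their partial inverses if and only if $y=ax+b$ in the finite adeles, with $a\in\Qz^\times_+$ and $b\in\Qz$.

The generators of $\cO_2$ act on $\{0,1\}^\Nz$ by prefixing a letter. They generate the relation $\Et$, for which $x$ and $y$ are equivalent if there are $k,l$ with $x_{k+i}=y_{l+i}$ for all $i$. These examples, and all actions of countable groups, fit into the following frame.

\begin{definition}
A \emph{system} on a Cantor set $X$ is a countable set $\cG$ of homeomorphisms between clopen subsets of $X$ which contains the identity and is closed under inverses, composition, restriction to clopen sets and finite disjoint unions. Its \emph{orbit relation} $E$ consists of the pairs $(x,gx)$, $g\in\cG$. We denote by $M$ the set of invariant Borel probability measures. The system
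\begin{itemize}
\item is \emph{minimal} if all orbits are dense;
\item is \emph{essentially free} if the fixed point set of each $g\in\cG$ has $\mu$-null boundary for all $\mu\in M$;
\item has \emph{comparison} if, for nonempty clopen sets $U,V$ with $\mu(U)<\mu(V)$ for all $\mu\in M$, some $g\in\cG$ maps all of $U$ into $V$;
\item is \emph{purely infinite} if it has comparison and $M$ is empty.
\end{itemize}
\end{definition}

Thus $\cG$ is purely infinite if and only if it maps $X$ into every nonempty clopen set. Such a system is minimal and essentially free.

Equivalence relations on two spaces are \emph{orbit equivalent} if a homeomorphism carries one onto the other. No continuity of cocycles is required. Invariance of a measure depends only on the relation, so an orbit equivalence preserves $M$. We write $[Y]_E$ for the saturation of a set $Y$, and say that a map is \emph{along} $E$ if its graph lies in $E$. Two relations \emph{agree on} a set if each of its points has the same class for both.

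Denote by $E_0$ the relation of differing in finitely many places on $\{0,1\}^I$, where $I$ is countably infinite. An \emph{embedding} of $(X,E)$ into $(X',E')$ is a continuous injection $c$ such that $xEy$ if and only if $c(x)E'c(y)$.

\begin{definition}
An equivalence relation is \emph{continuously hyperfinite} if it embeds into $E_0$.
\end{definition}

This property passes to restrictions and to finite products. We can now state the classification. Its proof is completed in section \ref{finite}.

\begin{theorem}\label{main}
For the orbit relation $E$ of a minimal, essentially free system with comparison the following are equivalent.
\begin{itemize}
\item[(a)] $E$ is continuously hyperfinite.
\item[(b)] $E$ is orbit equivalent to $\Et$ or to the orbit relation of a minimal homeomorphism.
\end{itemize}
Two such systems satisfying (a) are orbit equivalent if and only if some homeomorphism carries the invariant probability measures of one onto those of the other.
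\end{theorem}

\section{A continuous coding of the orbits}
We first show that condition (a) holds for the $ax+b$-group and for many other groups. The following lemma reduces this to choosing points in the orbits in an eventually invariant way.

\begin{lemma}\label{code}
Let $E$ be an equivalence relation on a zero-dimensional compact metric space $X$. Let $p_0=\id,p_1,p_2,\ldots$ be continuous maps $X\to X$ along $E$ such that
\begin{itemize}
\item[(a)] if $xEy$, then $p_n(x)=p_n(y)$ for all large $n$;
\item[(b)] on $L_k=\{(p_k(x),p_{k+1}(x)):x\in X\}$ the second projection is locally injective outside a finite set.
\end{itemize}
Then $E$ is continuously hyperfinite.
\end{lemma}
\begin{proof}
Partition the complement of the finite set in (b) into compact open sets on which the second projection is injective. Add finitely many clopen sets which separate the exceptional points. Evaluating the characteristic functions of all these sets at $(p_k(x),p_{k+1}(x))$ gives a continuous map $a_k$ from $X$ to finitely supported $0$-$1$ sequences. The point $p_k(x)$ is determined by $a_k(x)$ and $p_{k+1}(x)$.

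For $k<j$ consider the compact set of pairs $(x,y)$ with
$$d(p_k(x),p_k(y))\geq 1/j,\qquad a_l(x)=a_l(y)\quad (k\leq l<j).$$
On this set $p_j(x)\neq p_j(y)$. Hence there is a finite clopen partition of $X$ which separates $p_j(x)$ from $p_j(y)$ for all these pairs and all $k<j$. Let $b_j(x)$ be the tuple of values of its characteristic functions at $p_j(x)$, and put $c=(a_k,b_j)_{k,j}$.

If $xEy$, then $c(x)E_0c(y)$ by (a). Conversely, if $a_l(x)=a_l(y)$ and $b_l(x)=b_l(y)$ for all $l\geq k$, then $d(p_k(x),p_k(y))<1/j$ for all $j>k$. So $p_k(x)=p_k(y)$ and $xEy$. The case $k=0$ shows that $c$ is injective.
\end{proof}

Let a group $\Gamma$ act freely on a compact space and let $F\subset\Gamma$ be finite and symmetric. The \emph{$F$-components} of a subset $U$ are the components of the graph on $U$ with edges $(x,sx)$, $s\in F$. The action has \emph{dynamic asymptotic dimension} at most $d$ \cite{GWY} if, for each $F$, there is a cover by $d+1$ open sets whose $F$-components have uniformly bounded size. In a zero-dimensional space the cover can be taken to be a clopen partition.

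We use the following theorem of Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST}. \emph{Suppose that $\Gamma$ has a finite series of normal subgroups whose quotients are finite or torsion-free abelian of finite rank, or that $\Gamma$ is the lamplighter group $\Zz/2\wr\Zz$. Then every free action of $\Gamma$ on a zero-dimensional compact metric space has finite dynamic asymptotic dimension.}

Denote by $\cL$ the class of increasing unions of sequences of such groups. It contains the virtually polycyclic groups, the countable locally nilpotent groups, and the groups $K\rtimes\Lambda$ with $K$ a number field and $\Lambda\subset K^\times$. More generally it contains the amenable subgroups of $GL_n(\overline\Qz)$. Indeed, by the theorems of Tits and Lie--Kolchin, a finitely generated one has a normal subgroup of finite index which is triangular over a number field. The unipotent part of this subgroup is torsion-free nilpotent of finite rank, with finitely generated abelian quotient.

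\begin{theorem}\label{hyp}
Let $\Gamma\in\cL$ act on a zero-dimensional compact metric space $X$ so that each $g\neq1$ has only finitely many fixed points. Then the orbit relation is continuously hyperfinite.
\end{theorem}
\begin{proof}
As in the orthogonal marker method of \cite{GJ}, we keep the places where different $p_n$ jump apart from each other.

\emph{Step 1: partitions.} Let $X_f$ be the set of points with trivial stabilizer. Its complement is countable. Call a function on $X_f$ \emph{tame} if it extends to a function on $X$ with finitely many values which is locally constant outside a finite subset of $X\setminus X_f$. Any function of finitely many translates of tame functions is tame.

Write $\Gamma=\bigcup_{j\geq1}\Gamma_j$ as in the definition of $\cL$. For finite symmetric $T\subset\Gamma_j\setminus\{1\}$ let $\Omega_T$ be the space of maps $\kappa:\Gamma_j\to\{0,\ldots,|T|\}$ with $\kappa(sg)\neq\kappa(g)$ for $s\in T$. The action of $\Gamma_j$ on $\Omega=\prod_T\Omega_T$ by right translation is free. Let $d_j$ be its dynamic asymptotic dimension.

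We claim that for each finite symmetric $F\subset\Gamma_j$ there is a tame partition $U_0,\ldots,U_{d_j}$ of $X_f$ whose $F$-components have bounded size, together with a tame set containing exactly one point $z(C)$ of each component $C$. On $\Omega$ there are clopen sets with these properties, and they depend on finitely many factors $\Omega_T$. For each of these $T$, partition the set of points of $X$ not fixed by any $s\in T$ into compact open sets $A_m$ with $TA_m\cap A_m=\emptyset$. Colour $A_1,A_2,\ldots$ in turn, giving each point $x$ the least colour not yet used in $Tx$. This colouring is tame and defines an equivariant map $X_f\to\Omega_T$. Pulling back the clopen sets proves the claim.

\emph{Step 2: scales.} Put $k_j=d_{j+1}+2$. We choose finite symmetric sets $1\in F_j\subset\Gamma_j$ with union $\Gamma$ inductively. Given $F_j$, measure distances in the graph with edges $(x,sx)$, $s\in F_j$, and apply Step 1 to $F_j^{4k_j+2}$. We obtain the \emph{components of scale} $j$. Two of them in the same $U_i$ have distance greater than $4k_j+2$, and each component $C$ lies within a fixed distance $D_j$ of $z(C)$. Choose
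$$F_{j+1}\supset F_j^{4k_j+2D_j+2}.$$

We now define maps $p^j_n:X_f\to X_f$ for $1\leq j\leq n$ such that
\begin{itemize}
\item[$(*)$] for given $j$ and $x$, at most $d_j+2$ of the maps $p_n^j$ are non-constant on $F_jx$.
\end{itemize}
We use induction on $n$ and, for fixed $n$, descending induction on $j$. Put $p_n^n=\id$, and let $j<n$. Call an index $m>j$ \emph{active} at a component $C$ of scale $j$ if $p^{j+1}_m$ is non-constant on $F_{j+1}z(C)$. Let $a(n,C)$ be the number of active indices $m<n$. By $(*)$ it is at most $k_j$.

Given $x$, consider the components with $\dist(x,C)\leq 2a(n,C)$. There is at least one, and at most one in each $U_i$. Take the one with the least $i$ and put
$$q_n^j(x)=z(C),\qquad p_n^j=p_n^{j+1}\circ q_n^j .$$

Suppose that $p_n^j$, $n>j$, is non-constant on $F_jx$. Then so is $q^j_n$. Hence for some $C$ the inequality $\dist(\,\cdot\,,C)\leq2a(n,C)$ holds at one point of $F_jx$ and fails at another. It follows that
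$$\dist(x,C)\in\{2a(n,C),\,2a(n,C)+1\}.$$
Then $q_n^j(F_jx)\subset F_{j+1}z(C)$, so $n$ is active at $C$. Each $U_i$ contains at most one component within distance $2k_j+1$ of $x$, and different indices active at $C$ have different values $a(n,C)$. So each $U_i$ accounts for at most one $n>j$. This proves $(*)$.

\emph{Step 3: conclusion.} The map $q^j_n$ moves points by at most $2k_j+D_j$, so that $q_n^j(F_j^2x)\subset F_{j+1}x$. If $y\in F_jx$, it follows that $q_n^j\cdots q_n^1$ maps both $x$ and $y$ into $F_{j+1}x$. By $(*)$ we get $p_n^1(x)=p_n^1(y)$ for all but finitely many $n$.

We have $p^1_n(x)=g_n(x)x$ with $g_n$ tame. Extend $g_n$ to $X$, with values in a finite set $K_n$ and locally constant outside a finite set $Z_n$. We may assume that the $Z_n$ increase to $X\setminus X_f$. Choose a base point in each non-free orbit. Let $\kappa_n:X\to X$ be given by group elements on a clopen partition and send each point of $K_nZ_n$ to the base point of its orbit. Then
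$$p_n(x)=\kappa_n(g_n(x)x)$$
is continuous on all of $X$, and condition (a) of Lemma \ref{code} holds on free and non-free orbits alike. Each $L_k$ lies in the union of the graphs of finitely many group elements. Two such graphs meet in a finite set, so (b) holds as well.
\end{proof}

\begin{corollary}\label{tail}
The relation $\Et$ is continuously hyperfinite.
\end{corollary}
\begin{proof}
The lamplighter group acts on the one-point compactification of $\Fz_2((z))$ by $x\mapsto z^kx+b$, $b\in\Fz_2[z,z^{-1}]$. A nontrivial element has at most two fixed points. The restriction of the orbit relation to $\Fz_2[[z]]$ is $\Et$.
\end{proof}

\section{An absorption theorem for AF relations}
A \emph{tower partition} $\cA$ of a Cantor set $X$ is a finite partition into nonempty clopen \emph{levels}, grouped into \emph{towers}, with a compatible family of homeomorphisms (\emph{level maps}) between any two levels of the same tower. The relation generated by the level maps is called \emph{elementary}. For example, the fibres of a local homeomorphism $X\to X$ are the classes of an elementary relation. If $P\subset P'$ are elementary, then a tower partition for $P$ is refined by arbitrarily fine tower partitions for $P'$. This means that its levels and level maps are unions of the new ones.

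An \emph{AF relation} is a relation $R=\bigcup R_n$, given together with an increasing sequence of elementary relations $R_n$; see \cite{GPS2}. An \emph{$R$-map} is a homeomorphism between clopen sets which is along some $R_n$. Finitely many $R$-maps generate an elementary relation. An AF relation is the relation of eventual equality on the path space of a Bratteli diagram \cite{GPS2}, so it is continuously hyperfinite.

\begin{definition}
A compact set $Y\subset X$ is \emph{thin} for $R$ if each of its points has a dense class, and $\mu(Y)=0$ for every $R$-invariant Borel measure $\mu$ which is finite on some nonempty open set.
\end{definition}

\begin{lemma}\label{thin}
Let $Y$ be thin, $U$ nonempty and clopen, and $k\geq1$. There are a clopen set $W\supset Y$ and an $n$ such that $k|T\cap W|\leq|T\cap U|$ for every class $T$ of $R_n$. In particular $Y$ is nowhere dense, and some $R$-map sends a neighbourhood of $Y$ into $U$.
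\end{lemma}
\begin{proof}
Choose clopen sets $W_n$ decreasing to $Y$, with $W_0$ covered by the domains of $c$ many $R$-maps into $U$. If the claim fails, there are $R_n$-classes $T_n$ such that, for large $n$,
$$|T_n\cap W_0|\leq c|T_n\cap U|<ck|T_n\cap W_n|.$$
A weak limit point of the normalized counting measures on $T_n\cap W_0$ is an invariant probability measure for $R|_{W_0}$ which gives $Y$ mass at least $1/(ck)$. It extends to an invariant measure on $X$, a contradiction. The last assertions follow by taking $k=2$ and $k=1$.
\end{proof}

The next lemma is the new ingredient of the absorption theorem. Nothing is assumed about the restriction of $R$ to $Y$.

\begin{lemma}\label{split}
Let $Y$ be thin for $R$. There is an AF relation $R'\subset R$ such that
\begin{itemize}
\item[(a)] $R'$ agrees with $R$ outside $[Y]_R$;
\item[(b)] each $R'$-class in $[Y]_R$ is dense and contains exactly one point of $Y$.
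\end{itemize}
\end{lemma}
\begin{proof}
Enumerate the nonempty clopen sets as $U_0,U_1,\ldots$ and let $R_0$ be equality. The $R_n$-classes contained in an $R_{n+1}$-class $T$ will be called the \emph{children} of $T$. After passing to a subsequence, we find $R_n$-invariant clopen sets $W_n\supset Y$ with the following property: each $R_{n+1}$-class $T$ has at least $|T\cap W_n|$ children which meet $U_n$ and lie outside $W_n$. To see this, apply Lemma \ref{thin} to the thin set $[Y]_{R_n}$, to a clopen subset $U$ of $U_n$ disjoint from it, and to the maximal size $k$ of an $R_n$-class. Then shrink $W$ to an invariant set disjoint from $U$.

We connect the children of $T$ by edges, which we call edges of stage $n$. First join each point of $T\cap W_n$ to a point of a child as above, using different children for different points. Call these children \emph{pendants}. Then order the remaining children $T_1,\ldots,T_l$, pick $b_i\in T_i$, and join $b_{i-1}$ to $b_i$. All these choices are made tower by tower, so that the edges form finitely many graphs of $R$-maps.

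Now \emph{delete} the edge from $b_{i-1}$ to $b_i$ if both $T_i$ and $T_1\cup\ldots\cup T_{i-1}$ meet $Y$. Since $Y$ is closed, this is a closed condition. The remaining edges of all stages therefore form a countable union of graphs of $R$-maps, and they generate an AF relation $R'$.

Consider the remaining edges of stages less than $n$ inside an $R_n$-class. We claim that this graph is connected if the class misses $Y$, and that otherwise each component contains exactly one point of $Y$. This is clear for $n=0$. Assume it for the children of $T$. If $T$ misses $Y$, nothing is deleted. Otherwise the deletions cut the chain $T_1,\ldots,T_l$ into segments, each containing exactly one child $T_i$ that meets $Y$. The other children in the segment are connected and get attached to the component of $b_i$. Each pendant is connected, misses $Y$, and gets attached to a single point. This proves the claim for $T$.

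The claim gives (a) and the second part of (b). Finally, each $y\in Y$ lies in $W_n$ and is joined to a pendant meeting $U_n$. So its $R'$-class is dense.
\end{proof}

A homeomorphism \emph{commutes with} a tower partition if it preserves each level and commutes with the level maps. It can be prescribed arbitrarily on one level, the \emph{base}, of each tower.

\begin{lemma}\label{prod}
Let $\cA_1,\cA_2,\ldots$ be successively finer tower partitions whose relations exhaust $R$ and whose mesh tends to $0$. Let $g_n$ be an involution of $X$ which commutes with $\cA_n$ and is a union of level maps of $\cA_{n+1}$. Then $g_1\cdots g_n$ converges to a homeomorphism $u$ with $u^2=\id$ which preserves $R$. The points $u(x)$ and $g_1\cdots g_n(x)$ lie in the same level of $\cA_{n+1}$.
\end{lemma}
\begin{proof}
For $m>n$ the map $g_m$ commutes with $\cA_{n+1}$, hence with $g_n$. This gives uniform convergence to an involution, and the last assertion. If $\gamma$ is a level map of $\cA_{n+1}$, then $u\gamma u=(g_1\cdots g_n)\gamma(g_1\cdots g_n)$, which is along $R$.
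\end{proof}

The following is a relative form of known extension results, see \cite{GPS2} and \cite{MR}.

\begin{lemma}\label{homog}
Let $Y$ be closed and nowhere dense, and suppose that its points have dense and pairwise different $R$-classes. Let $B$ be an invariant $\sigma$-compact set disjoint from $Y$. Then every homeomorphism $\varphi$ of $Y$ extends to a homeomorphism of $X$ which preserves $R$ and is along $R$ on $B$.
\end{lemma}
\begin{proof}
Let $\alpha,\beta:Y\to X\setminus B$ be continuous injections whose images have the properties of $Y$. Call them $\cA$-\emph{close} if $\alpha(y)$ and $\beta(y)$ always lie in the same level of $\cA$. Suppose that this holds for a tower partition $\cA$ made of $R$-maps, that $\cA'$ refines $\cA$, and that $K\subset B$ is compact. We construct an involutive $R$-map $g$ which commutes with $\cA$, fixes $K$ pointwise, and makes $g\alpha$ and $\beta$ $\cA'$-close.

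Let $\rho$ be the projection onto the bases of $\cA$. Then $\rho\alpha$ is injective. Partition $Y$ into nonempty clopen sets $Y_i$ such that $\beta(Y_i)$ lies in one level $L_i$ of $\cA'$. The open set $\rho(L_i)\setminus\rho(K)$ contains $\rho\beta(Y_i)$. So we can choose pairwise disjoint nonempty clopen sets
$$U_i\subset\rho(L_i)\setminus(\rho(K)\cup\rho\alpha(Y)).$$
Finitely many $R$-maps with disjoint domains send $\rho\alpha(Y_i)$ into $U_i$. Together they are injective on this compact set, since its points are inequivalent. Hence they are injective on a clopen neighbourhood $W_i$. We take the $W_i$ disjoint from each other, from all $U_j$ and from $\rho(K)$, and inside the base containing $U_i$. Let $g$ exchange each $W_i$ with its image, fix the rest of the bases, and commute with $\cA$. Then $g\alpha(Y_i)\subset L_i$, as required.

Start with $\alpha=\id_Y$, $\beta=\varphi$ and $\cA_1=\{X\}$. Apply this step alternately to $\alpha$ and to $\beta$, with compact sets increasing to $B$. We get tower partitions $\cA_1,\cA_1',\cA_2,\cA_2',\ldots$ and involutions $g_n,g_n'$ commuting with $\cA_n,\cA_n'$ respectively. Since $\cA_{n+1}$ is chosen after $g_n$, and $\cA'_{n+1}$ after $g_n'$, we can arrange that Lemma \ref{prod} applies to both sequences. The limits satisfy $u|_Y=u'\varphi$. Each point of $B$ is fixed by almost all $g_n$ and $g_n'$, so $u$ and $u'$ are along $R$ on $B$. Thus $u'u$ is the required extension.
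\end{proof}

We also use the Glimm--Effros theorem in the following form \cite[3.4.5]{BK}. \emph{If a countable group acts by homeomorphisms on a Polish space without isolated points and has a dense orbit, then $E_0$ embeds into the orbit relation.} The orbit relation of a system is generated by countably many involutive homeomorphisms, so the theorem applies to it.

\begin{theorem}\label{absorb}
Let $R$ be an AF relation on $X$ and let $E_1,E_2\supset R$ be continuously hyperfinite equivalence relations. Let $B$ and $N$ be disjoint meagre $\sigma$-compact sets, invariant under $E_1$ and $E_2$. Assume that
\begin{itemize}
\item[(a)] all $R$-classes outside $B$ are dense, and all compact subsets of $N$ are thin;
\item[(b)] $E_1$ and $E_2$ agree on $B$, and both agree with $R$ outside $B\cup N$.
\end{itemize}
Then $E_1$ and $E_2$ are orbit equivalent.
\end{theorem}
\begin{proof}
We may assume that $N$ contains a point $y_0$. Write $N=\bigcup N_k$ with $N_k$ compact, and move $N_k$ by finitely many $R$-maps into the $1/k$-neighbourhood of $y_0$. Together with $y_0$ the images form a compact set $Y$ with $[Y]_R=N$.

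Let $Z$ be the one-point compactification of $Y\times(\Zz\setminus\{0\})$. Equip $Y\times\{k\}$ with the relation $E_1|_Y$ for $k>0$ and with $E_2|_Y$ for $k<0$, and make no other identifications. If $c_i$ embeds $E_i$ into $E_0$, send $(y,k)$ to the array whose $k$-th row consists of the appropriate $c_i(y)$ and infinitely many additional $1$'s, and whose other rows vanish. Send $\infty$ to $0$. This embeds $Z$ into $E_0$. By inserting infinitely many zeros we make the image a null set for the Bernoulli measure.

By the Glimm--Effros theorem, $E_0$ embeds into the restriction of $R$ to the dense $G_\delta$-set $X\setminus(B\cup N)$. An $R$-invariant measure which is finite on a nonempty open set is finite on the image, by (a). It is therefore a multiple of the Bernoulli measure there. Thus we may regard $Z$ as a thin subset of $X\setminus(B\cup N)$, on which $R$, $E_1$ and $E_2$ all induce the relation just defined.

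The thin set $\tilde Y=Y\cup Z$ is the one-point compactification of $Y\times\Zz$, with $Y$ as the copy numbered $0$. The shift $\varphi(y,k)=(y,k+1)$ carries $E_1|_{\tilde Y}$ onto $E_2|_{\tilde Y}$. Apply Lemma \ref{split} to $\tilde Y$. By Lemma \ref{homog} for $R'$, the shift extends to a homeomorphism $h$ which preserves $R'$ and is along $R'$ on $B$.

The set $[\tilde Y]_R$ is invariant under $h$, $E_1$ and $E_2$. The projection $p:[\tilde Y]_R\to\tilde Y$ along $R'$ satisfies $ph=\varphi p$, so $h$ carries $E_1$ onto $E_2$ on this set. On $B$ the two relations agree and $h$ preserves each class. On the rest of $X$ both agree with $R'$. Hence $h$ carries $E_1$ onto $E_2$.
\end{proof}

\section{Uniqueness of the purely infinite relation}
We compare an arbitrary purely infinite system with a model. Because the shift has periodic points, we add a clock to it. Let $\hat\Zz_2$ denote the $2$-adic integers and put
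$$X_0=\{0,1\}^\Nz\times\hat\Zz_2,\qquad \sigma(x_0x_1x_2\ldots,t)=(x_1x_2\ldots,t-1).$$
Let $S$ be the equivalence relation generated by $\sigma$. The class of $(x,t)$ contains $(wx,t+|w|)$ for every word $w$, so it is dense. Since $\sigma$ maps each of two disjoint clopen sets bijectively onto $X_0$, there is no invariant probability measure.

For $n\geq1$ let $i_n(t)$ be the integer in $[-2^n,2^n)$ which is congruent to $t$ modulo $2^{n+1}$. Then
\begin{equation}\label{clock}
i_n(t-1)=i_n(t)-1\quad\text{unless}\quad t\equiv2^n \bmod 2^{n+1},
\end{equation}
and for given $t$ the exception occurs for at most one $n$. The maps $p_n(x,t)=\sigma^{2^{n+2}+i_n(t)}(x,t)$ therefore satisfy (a) of Lemma \ref{code}. They satisfy (b) because $L_k$ lies in finitely many of the pairwise disjoint graphs of the $\sigma^m$. So $S$ is continuously hyperfinite.

We need two AF relations inside $S$. Put
\begin{gather*}
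A=\{0,1\}^\Nz\times\Zz,\qquad Z_0=\{0,1\}^\Nz\times\{0,-1\},\\
B=\{(x,t):\text{some finite word does not occur in }x\}.
\end{gather*}
The sets $A$ and $B$ are meagre, $\sigma$-compact and $S$-invariant.

\begin{lemma}\label{cores}
\begin{itemize}
\item[(a)] There is a minimal AF relation $R\subset S$ which agrees with $S$ outside $A$ and which generates $S$ together with $S|_{Z_0}$. Compact sets disjoint from $A$ are thin for $R$.
\item[(b)] There is an AF relation $R^*\subset S$ which agrees with $S$ outside $B$. Compact sets disjoint from $B$ are thin for $R^*$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that a closed set $C$ meets every nonempty closed forward invariant subset of $X_0$. Let $W_n$ be clopen sets decreasing to $C$. Every forward orbit enters $W_n$ in bounded time, and the fibres of the first entry map form an elementary relation. The union of these relations is AF and contains $(\xi,\sigma\xi)$ for all $\xi\notin C$.

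For (a) take $C=\{0,1\}^\Nz\times\{0\}$. The $R$-class of $(x,t)$ contains all $(wx,t+|w|)$ unless $t$ is a negative integer. In that case it contains all $(wx_mx_{m+1}\ldots,t-m+|w|)$ with $|w|\leq m$. So $R$ is minimal.

For (b) take $C=C_0\times\hat\Zz_2$, where $C_0$ consists of the sequences which are lexicographically at least as large as all their shifts. The largest element of a closed shift invariant set lies in $C_0$. An element of $C_0$ beginning with $1^k0$ omits $1^{k+1}$, so $C\subset B$.

Finally, let $\mu$ be $R$-invariant and finite on a nonempty open set. Its restriction to $X_0\setminus A$ is $S$-invariant. It is finite by minimality, and hence zero. The same argument applies to $R^*$ and $B$.
\end{proof}

The next result is a form of the generic hyperfiniteness theorem of \cite{SWW} in which the map is defined on the whole space.

\begin{proposition}\label{generic}
Let $E$ be the orbit relation of a purely infinite system $\cG$ on $X$. There is a homeomorphism $H:X_0\to X$ such that $H(S)\subset E$, and such that $H(S)$ agrees with $E$ outside an $E$-invariant meagre $\sigma$-compact set.
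\end{proposition}
\begin{proof}
Any two nonempty clopen sets $U,V\subset X$ are related by a homeomorphism along $E$, by the argument of \cite{GW}. Namely, choose equivalent points $x\in U$ and $y\in V$. Using $\cG$, map the complement of a small clopen neighbourhood of $x$ into $V\setminus\{y\}$. Then map what is left of $V$, except for a small clopen neighbourhood of $y$, into what is left of $U\setminus\{x\}$. Continue back and forth, and finally send $x$ to $y$.

By the Glimm--Effros theorem, applied to the complement of one orbit, $S|_{Z_0}$ embeds into $E$ with nowhere dense image. A homeomorphism between closed nowhere dense subsets of Cantor sets extends to the ambient spaces \cite{KR}. So there is a homeomorphism $H:X_0\to X$ with $H(S|_{Z_0})\subset E$.

We now modify $H$. At each stage we have a tower partition $\cA$ of $X_0$ made of $R$-maps, whose relation $P$ satisfies $H(P)\subset E$. Initially $\cA=\{X_0\}$. The set $Z=[Z_0]_P$ is closed and nowhere dense, and $H(S|_Z)\subset E$. A \emph{move} replaces $H$ by $Hk$, where $k$ is a homeomorphism which commutes with $\cA$ and fixes $Z$ pointwise. A move changes neither $H|_{Z_0}$, nor the images of the levels, nor $H\gamma H^{-1}$ for a level map $\gamma$. We use moves for two purposes.

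\emph{Merging two towers.} Let $\gamma:L\to L'$ be an $R$-map between levels of different towers. On the image of $K=L\cap Z\cap\gamma^{-1}Z$ the map $H\gamma H^{-1}$ is along $E$. Partition $L\setminus K$ into nonempty clopen sets $V_i$, with diameters tending to $0$ if there are infinitely many, such that $V_i$ or $\gamma V_i$ misses $Z$. Choose homeomorphisms $e_i:HV_i\to H\gamma V_i$ along $E$. Put
\begin{align*}
k&=H^{-1}e_iH\gamma^{-1}\ \text{ on }\gamma V_i&&\text{if }\gamma V_i\cap Z=\emptyset,\\
k&=H^{-1}e_i^{-1}H\gamma\ \text{ on }V_i&&\text{otherwise,}
\end{align*}
and let $k$ be the identity on the rest of $L\cup L'$ and on all other towers. This defines a move, after which $H\gamma H^{-1}$ is along $E$ everywhere. We may then merge the two towers along $\gamma$. By subdividing and merging finitely often we can enlarge $P$ to any $R_n$ containing it.

\emph{Capturing an element $g\in\cG$} with nonempty domain. We arrange that $g$ is along $H(P)$ on some nonempty open set. If this is not yet the case, put $f=H^{-1}gH$ and choose $\xi$ with $\xi,f\xi\notin Z$ and $(\xi,f\xi)\notin P$. After subdivision, $\xi$ and $f\xi$ lie in levels $L,L'$ of different towers disjoint from $Z$. Since $R$ is minimal, there is an $R$-map $\gamma$ on a small clopen neighbourhood $V\subset L$ of $\xi$ such that $\gamma V$ and $fV$ are proper subsets of $L'$. Choose a homeomorphism $k$ of $L'$ with $k\gamma=f$ on $V$. After the corresponding move $H\gamma H^{-1}=g$ on $HV$. Now subdivide so that $V$ and $\gamma V$ are levels, and merge their towers along $\gamma$.

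Alternate these operations so that $P$ exhausts $R$, every $g$ is captured, and the meshes of $\cA$ and $H\cA$ tend to $0$. The maps converge to a homeomorphism $H$ with $H(R)\subset E$ and $H(S|_{Z_0})\subset E$. Thus $H(S)\subset E$. Since $\cG$ is closed under restriction, each $g\in\cG$ is along $H(S)$ outside a closed nowhere dense set. The saturation of the union of these sets is the required exceptional set.
\end{proof}

The exceptional set may meet $B$, so Theorem \ref{absorb} does not apply yet. We put it in general position.

\begin{proposition}\label{position}
Let $N\subset X_0$ be meagre, $\sigma$-compact and $S$-invariant. There is a homeomorphism $h$ of $X_0$ which preserves $S$ and satisfies $h(B)\cap N=\emptyset$.
\end{proposition}
\begin{proof}
Translations of the clock preserve $S$ and $B$. By the Kuratowski--Ulam theorem we may therefore assume that $\{x:(x,0)\in N\}$ is meagre. Write this set as an increasing union of closed nowhere dense sets $F_n$.

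We first separate $B$ from $N$ inside $A$. Choose intervals $J_n=[a_n,b_n)$ inductively, starting from $b_0=0$. Take $a_n>b_{n-1}+2^{n+1}$. Since $F_n$ is nowhere dense, there is a word $w_n$ which occurs at position $a_n$ in no element of $F_n$. The proportion of words of length $l$ which omit some word of length $n$ tends to $0$ as $l\to\infty$. So for large $b_n$ there is a permutation $\pi_n$ of the words of length $b_n-a_n$ which sends each such word to a word beginning with $w_n$.

Define $h_1(x,t)$ by keeping $t$ and applying $\pi_n$ to the letters of $x$ in the window $J_n+i_n(t)$, for all $n\geq1$. The windows are disjoint subsets of $\Nz$, so $h_1$ is a homeomorphism. By \eqref{clock}, $h_1\sigma\xi$ and $\sigma h_1\xi$ have the same clock and differ in finitely many letters. Thus they are $S$-equivalent. The same holds for $h_1^{-1}$, so $h_1$ preserves $S$. If $(x,0)\in B$, then $h_1(x,0)$ shows $w_n$ at position $a_n$ for all large $n$, and is not in $N$. Every class in $A$ contains a point with clock $0$. Therefore $B'=h_1(B)$ satisfies
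$$B'\cap N\cap A=\emptyset .$$

We remove the rest of the intersection using $R$. Write $B'$ and $N$ as increasing unions of compact sets $B_n$ and $N_n$. We construct $\cA_n$ and $g_n$ as in Lemma \ref{prod}. Given $\cA_n$, let $\tilde B,\tilde N,\tilde Z$ be the saturations of $B_n,N_n,Z_0$ under its relation. They are closed and nowhere dense. The set $\tilde B\cap\tilde N$ misses $A$, so it is thin for $R$ and disjoint from $\tilde Z$. For each base $L$, Lemma \ref{thin} gives an $R$-map from a clopen neighbourhood $W\subset L\setminus\tilde Z$ of $L\cap\tilde B\cap\tilde N$ onto a set
$$W'\subset L\setminus(\tilde B\cup\tilde N\cup\tilde Z\cup W).$$
Let $g_n$ exchange $W$ and $W'$ in each base, fix the rest of the bases, and commute with $\cA_n$. Then $g_n\tilde B$ misses $\tilde N$, so $g_1\cdots g_n(B_n)$ misses $N_n$. Choose $\cA_{n+1}$ so fine that no level meets both of these compact sets.

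The limit $u$ satisfies $u(B')\cap N=\emptyset$. It preserves $R$ and fixes $Z_0$ pointwise, so it preserves $S$. Put $h=uh_1$.
\end{proof}

\begin{theorem}\label{pi}
If the orbit relation $E$ of a purely infinite system is continuously hyperfinite, then it is orbit equivalent to $\Et$.
\end{theorem}
\begin{proof}
By Proposition \ref{generic} we may assume that $E$ is a relation on $X_0$ which contains $S$ and agrees with $S$ outside an $E$-invariant meagre $\sigma$-compact set $N$. By Proposition \ref{position} we may also assume that $N\cap B=\emptyset$. By Lemma \ref{cores} (b), Theorem \ref{absorb} applies to $R^*$ with $E_1=E$ and $E_2=S$. So $E$ is orbit equivalent to $S$. By Corollary \ref{tail} this holds in particular for $\Et$.
\end{proof}

Let $K$ be a number field with ring of integers $\fo$ and ring of finite adeles $\Az_f$, and let $\Lambda$ be a subgroup of $K^\times$. Denote by $E(K,\Lambda)$ the restriction to $\hat\fo$ of the orbit relation of $K\rtimes\Lambda$ on $\Az_f$. The algebras $\cQ_\Nz$ and $\cQ_\Zz$ of \cite{Cu} belong to $E(\Qz,\Qz_+^\times)$ and $E(\Qz,\Qz^\times)$.

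\begin{corollary}\label{examples}
The following relations are orbit equivalent to $\Et$.
\begin{itemize}
\item[(a)] $E(K,\Lambda)$, whenever $\Lambda$ contains an element of norm $\neq\pm1$.
\item[(b)] The relation of having a common tail on an infinite irreducible one-sided shift of finite type.
\item[(c)] $E\times\Et$, for the orbit relation $E$ of any minimal continuously hyperfinite system.
\end{itemize}
\end{corollary}
\begin{proof}
(a) A nontrivial affine map has at most two fixed points in the one-point compactification of $\Az_f$. So $E(K,\Lambda)$ is continuously hyperfinite for every $\Lambda$, by Theorem \ref{hyp}. Any two compact open subsets of $\Az_f$ are finite unions of cosets of some $m\hat\fo$, and $K$ permutes these cosets transitively. Hence the one with smaller Haar measure can be translated piecewise into the other. By assumption $a\hat\fo$ has arbitrarily small measure for suitable $a\in\Lambda$, so the system is purely infinite.

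(b) Number the letters. The substitution $a\mapsto1^a0$ embeds the relation into $\Et$. Prefixing suitable words maps the space into any given cylinder set.

(c) Let $X$ be the space of $E$ and $U\times V$ a nonempty clopen rectangle. Partition $X$ into $k$ clopen sets, each of which can be mapped into $U$. Combining these maps with $k$ maps of $\{0,1\}^\Nz$ onto disjoint subsets of $V$ shows that the product is purely infinite.
\end{proof}

\begin{remark}
One and the same equivalence relation is thus the orbit relation of groupoids with $C^*$-algebras $\cO_2,\cO_3,\ldots$ and $\cQ_\Nz$. In particular the $K$-groups computed in \cite{Cu} are not invariants of the orbit structure. By \cite{BL}, an orbit equivalence between $E(K,K^\times)$ and $E(L,L^\times)$ can be induced by an isomorphism of the groupoids only if $K\cong L$.
\end{remark}

\section{The case of systems with invariant measures}\label{finite}
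Let now $\cG$ be minimal and essentially free with comparison. Assume that $M\neq\emptyset$ and that $E$ is continuously hyperfinite. We construct an AF relation which agrees with $E$ outside a countable union of thin sets.

In this section all level maps are required to lie in $\cG$. Let $F\subset\cG$ be finite and closed under inverses. An elementary relation $P$ \emph{captures $F$ off} a clopen set $D$ if $(x,gx)\in P$ for all $g\in F$ and all $x\notin D$ in the domain of $g$. The second half of the next proof is a uniform version of the exhaustion argument in \cite{CFW}.

\begin{lemma}\label{capture}
Given an elementary relation $P$, a set $F$ as above and $\varepsilon>0$, there is an elementary $P'\supset P$ which captures $F$ off a set $D$ with $\mu(D)<\varepsilon$ for all $\mu\in M$.
\end{lemma}
\begin{proof}
Consider first a single measure $\mu$. Let $\rho$ be the projection onto the bases of $P$. The embedding into $E_0$ exhibits $E$ as an increasing union of closed relations with finite classes. A Borel selector $f$ for a sufficiently large one satisfies $f\rho(gx)=f\rho(x)$, for all $g\in F$ defined at $x$, outside a set of measure less than $\varepsilon$.

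The map $f$ is given by elements of $\cG$ on a countable Borel partition. By regularity of $\mu$ we can change it on a set of arbitrarily small measure so that the partition becomes finite and clopen. The estimate persists, since preimages under $\rho$ increase measure by a bounded factor. The coincidence set of $f\rho g$ and $f\rho$ is now locally the fixed point set of an element of $\cG$, so its boundary is null. The exceptional set therefore lies in a clopen set $D$ with $\mu(D)<\varepsilon$. The fibres of $f\rho$ give $P'$.

Since $M$ is compact, there are elementary relations $P_1,\ldots,P_k\supset P$ capturing $F$ off sets $D_1,\ldots,D_k$, such that $\min_i\mu(D_i)<\varepsilon^2$ for every $\mu\in M$. Put $W_0=X$. For $i=1,\ldots,k$ call a class $T$ of $P_i$ \emph{good} if
$$|T\cap D_i|<\varepsilon\,|T\cap W_{i-1}|,$$
and obtain $W_i$ from $W_{i-1}$ by removing the good classes. The $W_i$ are clopen and $P$-invariant. Let the classes of $P'$ be the sets $T\cap W_{i-1}$ with $T$ a good class of $P_i$, and the $P$-classes in $W_k$.

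Every class $T$ of $P_i$ satisfies $\varepsilon|T\cap W_k|\leq|T\cap D_i|$. Hence $\mu(W_k)<\varepsilon$ for all $\mu\in M$. The set $D'=\bigcup_iD_i\cap(W_{i-1}\setminus W_i)$ occupies a proportion at most $\varepsilon$ of each class of $P'$, so $\mu(D')\leq\varepsilon$. Suppose that $g\in F$, $(x,gx)\notin P'$ and $x\notin W_k$. Whichever of $x$ and $gx$ is removed first then lies in $D'$. Thus $P'$ captures $F$ off $W_k\cup D'\cup\bigcup_{g\in F}g^{-1}D'$. This set has measure less than $(2+|F|)\varepsilon$, which suffices.
\end{proof}

As in \cite{KS}, comparison turns smallness in measure into smallness in each class.

\begin{lemma}\label{spread}
Let $P$ be elementary, $U$ nonempty and clopen, and $0<\varepsilon\leq1$. Let $D$ be clopen with $\mu(D)<\varepsilon^2/100$ for all $\mu\in M$. There is an elementary $P'\supset P$ each of whose classes $T$ meets $U$ and satisfies $|T\cap D|\leq2\varepsilon|T|$.
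\end{lemma}
\begin{proof}
Let $\rho$ be the projection onto the bases. By minimality there is a retraction of $\rho(X)$ onto $\rho(U)$ which is piecewise in $\cG$. So we can enlarge $P$ until all classes meet $U$. Let $l$ be the maximal size of a class after this. Repeating the argument with $l$ disjoint clopen sets gives a larger relation whose classes have at least $l$ points. Divide each of them, tower by tower, into unions of $P$-classes with between $l$ and $3l$ points. We may thus assume that all classes of $P$ have between $l$ and $3l$ points.

Let $V$ be the set of base points of the classes $T$ with $|T\cap D|>\varepsilon|T|$, and $V'$ the set of the other base points. For $\mu\in M$ we have $\mu([V]_P)<\varepsilon/100$, whence
$$\mu(V)<\frac{\varepsilon}{100\,l},\qquad \mu(V')>\frac1{6l}.$$
For $k=\lceil3/\varepsilon\rceil$ this gives $k\mu(V)<\mu(V')$. Applying comparison $k$ times, we map $V$ onto $k$ disjoint subsets of $V'$. Add these maps to $P$. A new class $T$ has at least $kl$ points, and $|T\cap D|\leq3l+\varepsilon|T|\leq2\varepsilon|T|$.
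\end{proof}

We use two results of Giordano, Putnam and Skau \cite{GPS1}, \cite{GPS2}. \emph{Every minimal AF relation on a Cantor set is orbit equivalent to the orbit relation of a minimal homeomorphism. Two minimal homeomorphisms of Cantor sets are orbit equivalent if and only if a homeomorphism identifies their sets of invariant probability measures.}

\begin{theorem}\label{affable}
Under the assumptions of this section, $E$ is orbit equivalent to the orbit relation of a minimal homeomorphism.
\end{theorem}
\begin{proof}
Let finite sets $F_n$, closed under inverses, increase to $\cG$, and enumerate the nonempty clopen sets as $U_n$. Lemmas \ref{capture} and \ref{spread} give an increasing sequence of elementary relations $R_n$ capturing $F_n$ off sets $D_n$, such that each class $T$ of $R_n$ meets $U_n$ and satisfies $|T\cap D_n|\leq|T|/n$. The AF relation $R=\bigcup R_n\subset E$ is minimal. The $\sigma$-compact set
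$$N=\Bigl[\,\bigcup_m\bigcap_{n\geq m}D_n\Bigr]_R$$
is null for every finite $R$-invariant measure. By minimality its compact subsets are thin, and so it is meagre. If $xEy$ and $(x,y)\notin R$, then $x$ and $y$ lie in $D_n$ for all large $n$. Thus $N$ is $E$-invariant, and $E$ agrees with $R$ outside $N$. By Theorem \ref{absorb}, with $B=\emptyset$, the relation $E$ is orbit equivalent to $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorems \ref{pi} and \ref{affable}, (a) implies (b). The converse follows from Corollary \ref{tail} and from Theorem \ref{hyp} for $\Zz$. The last assertion follows from Theorem \ref{pi} if there are no invariant measures, and otherwise from Theorem \ref{affable} and the classification of minimal homeomorphisms.
\end{proof}

\begin{corollary}
Every free minimal action of a group in $\cL$ on the Cantor set is orbit equivalent to a minimal homeomorphism. Two such actions, possibly of different groups, are orbit equivalent if and only if a homeomorphism identifies their sets of invariant probability measures.
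\end{corollary}
\begin{proof}
The groups in $\cL$ are elementary amenable, so $M\neq\emptyset$. A free action of a countably infinite elementary amenable group on the Cantor set is almost finite \cite{KN}, and therefore has comparison \cite{Ke}. Now apply Theorems \ref{hyp} and \ref{main}.
\end{proof}

We finally complete the list of the $ax+b$-relations.

\begin{corollary}
Let $K$ be a number field and $\Lambda$ a subgroup of $K^\times$. If all elements of $\Lambda$ have norm $\pm1$, then $E(K,\Lambda)$ is orbit equivalent to the orbit relation of $x\mapsto x+1$ on $\hat\Zz$. Otherwise it is orbit equivalent to $\Et$.
\end{corollary}
\begin{proof}
The second case is Corollary \ref{examples} (a). In the first case the Haar measure is the unique invariant probability measure. The system is minimal and essentially free, and the proof of Corollary \ref{examples} (a) gives comparison and continuous hyperfiniteness. With their Haar measures, both $\hat\fo$ and $\hat\Zz$ are homeomorphic to the product of finite sets of prime order with uniform measures, each prime occurring infinitely often. So Theorem \ref{main} applies.
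\end{proof}

\begin{thebibliography}{99}
\bibitem{BK} H. Becker and A. S. Kechris, \emph{The descriptive set theory of Polish group actions}, London Math. Soc. Lecture Note Ser. 232, Cambridge Univ. Press, 1996.
\bibitem{BL} C. Bruce and X. Li, \emph{Algebraic actions II. Groupoid rigidity}, arXiv:2301.04459.
\bibitem{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward and R. Tucker-Drob, \emph{Borel asymptotic dimension and hyperfinite equivalence relations}, Duke Math. J. 172 (2023).
\bibitem{CFW} A. Connes, J. Feldman and B. Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems 1 (1981).
\bibitem{Cu} J. Cuntz, \emph{$C^*$-algebras associated with the $ax+b$-semigroup over $\Nz$}, in: $K$-theory and noncommutative geometry, Eur. Math. Soc., 2008.
\bibitem{DJK} R. Dougherty, S. Jackson and A. S. Kechris, \emph{The structure of hyperfinite Borel equivalence relations}, Trans. Amer. Math. Soc. 341 (1994).
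\bibitem{GJ} S. Gao and S. Jackson, \emph{Countable abelian group actions and hyperfinite equivalence relations}, Invent. Math. 201 (2015).
\bibitem{GMPS} T. Giordano, H. Matui, I. F. Putnam and C. F. Skau, \emph{Orbit equivalence for Cantor minimal $\Zz^d$-systems}, Invent. Math. 179 (2010).
\bibitem{GPS1} T. Giordano, I. F. Putnam and C. F. Skau, \emph{Topological orbit equivalence and $C^*$-crossed products}, J. Reine Angew. Math. 469 (1995).
\bibitem{GPS2} T. Giordano, I. F. Putnam and C. F. Skau, \emph{Affable equivalence relations and orbit structure of Cantor dynamical systems}, Ergodic Theory Dynam. Systems 24 (2004).
\bibitem{GW} E. Glasner and B. Weiss, \emph{Weak orbit equivalence of Cantor minimal systems}, Internat. J. Math. 6 (1995).
\bibitem{GWY} E. Guentner, R. Willett and G. Yu, \emph{Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and $C^*$-algebras}, Math. Ann. 367 (2017).
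\bibitem{Ke} D. Kerr, \emph{Dimension, comparison, and almost finiteness}, J. Eur. Math. Soc. 22 (2020).
\bibitem{KN} D. Kerr and P. Naryshkin, \emph{Elementary amenability and almost finiteness}, arXiv:2107.05273.
\bibitem{KS} D. Kerr and G. Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. 374 (2020).
\bibitem{KR} B. Knaster and M. Reichbach, \emph{Notion d'homog\'en\'eit\'e et prolongements des hom\'eomorphies}, Fund. Math. 40 (1953).
\bibitem{LL} X. Li and W. L\"uck, \emph{$K$-theory for ring $C^*$-algebras: the case of number fields with higher roots of unity}, J. Topol. Anal. 4 (2012).
\bibitem{Ma} H. Matui, \emph{An absorption theorem for minimal AF equivalence relations on Cantor sets}, J. Math. Soc. Japan 60 (2008).
\bibitem{MR} J. Melleray and S. Robert, \emph{From invariant measures to orbit equivalence, via locally finite groups}, Ann. H. Lebesgue 6 (2023).
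\bibitem{SS} S. Schneider and B. Seward, \emph{Locally nilpotent groups and hyperfinite equivalence relations}, arXiv:1308.5853.
\bibitem{SWW} D. Sullivan, B. Weiss and J. D. M. Wright, \emph{Generic dynamics and monotone complete $C^*$-algebras}, Trans. Amer. Math. Soc. 295 (1986).
\end{thebibliography}

\end{document}
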